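\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Subpolynomial functions along primes in short intervals]{Uniform distribution of subpolynomial functions along primes in short intervals and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a subpolynomial function from a Hardy field and let $\theta>1/9$. We show that $f(p)$ is uniformly distributed mod $1$ in almost all intervals of length about $x^\theta$ exactly when $f(n)$ is, and exactly when $x^\theta|f'(x)-P'(x)|\to\infty$ for all $P\in\mathbb Q[x]$. Functions close to a polynomial with an irrational coefficient form the one exception: for them we need $\theta>1/3$. The case $\theta=1$ is the theorem of Bergelson, Kolesnik and Son. For general $f$, earlier methods stop at $\theta=1/3$. Some ergodic and combinatorial consequences are given.
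\end{abstract}
\maketitle

\section{Introduction}

In \cite{BKS}, Bergelson, Kolesnik and Son carried Boshernitzan's criterion \cite{Bos} over from the integers to the set $\cP=\{p_1<p_2<\cdots\}$ of primes. Recall that a \emph{Hardy field} is a field of germs of real functions at $+\infty$ which is closed under differentiation. Enlarging it if necessary, we assume that it contains the constants and all real powers of $x$. A germ is \emph{subpolynomial} if it is $O(x^C)$ for some $C$.

\begin{Theorem}[Theorem 3.1 in \cite{BKS}]\label{old}
Let $f$ be a subpolynomial function from a Hardy field. Each of the sequences $(f(n))_{n\in\mathbb N}$ and $(f(p))_{p\in\cP}$ is u.d.\ mod $1$ if and only if $|f(x)-P(x)|/\log x\to\infty$ for all $P\in\mathbb Q[x]$.
\end{Theorem}

Weighted forms of this theorem appear in \cite{BKS2}. Along the integers, Bergelson and Reilly \cite{BR} treat rapidly growing weights, which amounts to averaging over short intervals. Here we ask how short an interval of \emph{primes} can be and still exhibit uniform distribution.

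The known approach, used in \cite{KT}, replaces $f$ by a Taylor polynomial and applies an estimate for polynomial phases. Such estimates hold in all intervals of length $x^{3/5+\eps}$ \cite{MPPTW}. For almost all intervals the best result known to us is the following. In it, $\Lambda$ is the von Mangoldt function and $\Lambda_w$ is the indicator function of the integers with no prime factor $\le w$, normalized to have mean $1$.

\begin{Theorem}[Theorem 1.3(i) in \cite{MRSTT}, applied to polynomial phases]\label{third}
Let $1/3<\theta<1$, $\eps>0$, $A>0$, $P\in\mathbb R[x]$ and $H\asymp X^\theta$. If $w$ is large and $X$ is large in terms of $w$, then
$$\Big|\sum_{x<n\le x+H}(\Lambda(n)-\Lambda_w(n))e(P(n))\Big|\le\eps H$$
for all $x\in[X,2X]$ outside a set of measure $O(X\log^{-A}X)$. The estimate is uniform over $P$ of a given degree.
\end{Theorem}

Smaller exponents have been obtained for special phases: $8/33$ for a fixed linear phase \cite{MRT1}, and $2/15$ when there is no phase \cite{GM}. These results rest on Dirichlet polynomials, into which a phase such as $e(n^{5/2})$ does not usefully decompose. We reach the exponent $1/9$ for phases of this kind.

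\begin{Definition}
Let $\cA$ be $\mathbb N$ or $\cP$. The sequence $(f(n))_{n\in\cA}$ is \emph{u.d.\ mod $1$ at scale $H$} if the following holds for all $\kappa\in(0,1]$ and $h\in\mathbb Z\setminus\{0\}$. As $x\to\infty$ outside a set of density zero, the interval $I_x=(x,x+\kappa H(x)]$ meets $\cA$ and
$$\frac1{|\cA\cap I_x|}\sum_{n\in\cA\cap I_x}e(hf(n))\to0 .$$
\end{Definition}

The parameter $\kappa$ excludes accidents, such as $f$ increasing by exactly $1$ on each interval. We put
$$c(f)=\inf\{c\ge0: f-P=O(x^c)\text{ for some }P\in\mathbb R[x]\}.$$
We call $f$ \emph{$\theta$-exceptional} if $|f-P|\le x^{1-\theta+o(1)}$ for some $P\in\mathbb R[x]$ with $P-P(0)\notin\mathbb Q[x]$.

\begin{Theorem}[proved in Section 3]\label{main}
Let $f$ and $H$ belong to the same Hardy field, with $f$ subpolynomial and $x^\theta\le H(x)\le x$ for large $x$, where $\theta>1/9$. If $f$ is $\theta$-exceptional, assume that $\theta>1/3$. Then the following are equivalent.
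\begin{enumerate}
\item $(f(n))_{n\in\mathbb N}$ is u.d.\ mod $1$ at scale $H$.
\item $(f(p))_{p\in\cP}$ is u.d.\ mod $1$ at scale $H$.
\item $H(x)\,|f'(x)-P'(x)|\to\infty$ for all $P\in\mathbb Q[x]$.
\end{enumerate}
\end{Theorem}

For $H(x)=x$, (1) and (2) express ordinary uniform distribution, and L'Hospital's rule turns (3) into Boshernitzan's condition. So Theorem \ref{main} contains Theorem \ref{old}. It also shows, for instance, that $p^{5/2}$, $p\log p$ and $\sqrt2p^3+p^{0.9}$ are u.d.\ at scale $x^\theta$ for every $\theta\in(1/9,1]$.

Here is a consequence for ordinary uniform distribution, in which the perturbation need not come from a Hardy field. Ergodic and combinatorial consequences are given in Section 4.

\begin{Theorem}[proved in Section 4]\label{pert}
Let $f$ be a subpolynomial function from a Hardy field with $c(f)\ge8/9$. Let $(b_n)$ be any real sequence with $b_{n+1}-b_n=O(n^{-\theta})$ for some $\theta>1/9$. Then $(f(p_n)+b_n)_{n\in\mathbb N}$ is u.d.\ mod $1$.
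\end{Theorem}

One expects Theorem \ref{main} to hold for all $\theta>0$, with no exceptional class. We do not prove this. It would imply that almost all intervals of length $x^\eps$ contain primes, which is open. For exceptional $f$ we only apply Theorem \ref{third} and claim nothing new.

The proof bounds a bilinear form by the trace of a power of a matrix. The trace is a sum over closed walks in the graph of relations $pm\approx p'm'$. Once the primes are fixed, the walks are the lattice points of a thin tube. We show that almost every tube is evenly filled, so that it splits into long progressions on which van der Corput's method applies.

The idea of expanding a trace and applying Poisson summation comes from Guth and Maynard \cite{GM}. Cycles in graphs of this kind were used in \cite{MRT2}, and closed walks in a divisibility graph in \cite{HR}. The sieve decomposition is in the style of \cite{Har}. For slowly varying $f$ we also need to count primes in almost all intervals of length $x^{1/9+\eps}$, and the same count of walks supplies this.

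Section 2 contains the lemmas on Hardy fields, the classical tools and the count of walks. Theorem \ref{main} is proved in Section 3, and the applications in Section 4.

\subsection*{Notation}
\begin{enumerate}
\item $e(x)=\exp(2\pi ix)$, and $\cP_N=\cP\cap(N,2N]$.
\item $X$ is large, $\eps,\eta>0$ are small and fixed, and $A$ is fixed but arbitrarily large. The letter $\sigma$ denotes a positive constant, not always the same one. It and the constants in $\ll$, $\asymp$ may depend on all fixed data.
\item $Y=X^\delta$, where $\delta$ is a sufficiently small absolute multiple of $\eps$. We write $a\lessapprox b$ if $a\ll Y^Cb$ with an absolute constant $C$.
\item $\varrho(n,w)$ is $1$ if $n$ has no prime factor $\le w$, and $0$ otherwise. Dirichlet convolution is written $*$.
\end{enumerate}

\section{Preliminaries}

\subsection{Derivatives of functions from Hardy fields}\mbox{}

If $u$ lies in a Hardy field and $x^{-C}\le|u|\le x^C$, then $xu'/u$ has a finite limit $b$, and $|u|=x^{b+o(1)}$ by L'Hospital's rule. In particular $|u(x)|\asymp|u(X)|$ for $x\asymp X$.

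\begin{Lemma}[cf.\ Section 2.1 in \cite{BKS}]\label{hardy}
Let $f$ be a subpolynomial function from a Hardy field and let $c=c(f)$. Then $f=P+g$ with $P\in\mathbb R[x]$, $|g|\le x^{c+o(1)}$ and $|g'|\le x^{c-1+o(1)}$. If $c>0$, then for every large integer $q$ the function $G=x^qf^{(q)}$ satisfies $|G|=x^{c+o(1)}$ and $xG'/G\to c$.
\end{Lemma}

\begin{proof}
Subtracting leading monomials, we reach $g$ such that $g/x^i$ tends to $0$ or $\pm\infty$ for each integer $i\ge0$. Then $|g-P_1|\gg|g|$ for all polynomials $P_1$, so $\max(|g|,1)=x^{c+o(1)}$. As $g'$ is eventually monotone, $x|g'(x)|\ll|g(x/2)|+|g(x)|+|g(2x)|$.

Let $c>0$. We show by induction that $u=g^{(i)}$ satisfies $|u|=x^{c-i+o(1)}$. If $i\ne c$, the step from $i$ to $i+1$ follows from $xu'/u\to c-i$. If $i=c$, then $u$ tends to $0$ or $\pm\infty$. So $u'/u$ is not integrable, and comparison with the powers of $x$ gives $|u'/u|=x^{-1+o(1)}$. Now take $q>\deg P$.
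\end{proof}

\subsection{Classical lemmas}\mbox{}

\begin{Lemma}[van der Corput; Theorem 5.13 in \cite{Ti}]\label{vdc}
Let $q\ge4$ and $R=2^{q-1}$. If $\phi\in C^q[0,S]$ is real, $S\ge1$ and $0<\beta\le|\phi^{(q)}|\le h\beta$, then
$$\sum_{0<s\le S}e(\phi(s))\ll h^{2/R}S\beta^{1/(2R-2)}+S^{1-2/R}\beta^{-1/(2R-2)}.$$
\end{Lemma}

\begin{Lemma}\label{dir}
Let $D(t)=\sum_{n\le L}d_nn^{-it}$ and $\Sigma=\sum|d_n|^2$. Let $T\ge2$, let $\mathcal T\subset[-T,T]$ be $1$-separated, and let $\chi$ be a fixed Dirichlet character.
\begin{enumerate}[(i)]
\item $\int_{-T}^T|D|^2\ll(T+L)\Sigma$ and $\sum_{\mathcal T}|D|^2\ll(T+L)\Sigma\log2L$.
\item $\sum_{\mathcal T}|D|^2\ll(L+|\mathcal T|T^{1/2})\Sigma\log2T$.
\item $\int_{-T}^T|L(\frac12+it,\chi)|^4dt\ll T\log^4T$.
\item $\sum_{p\in\cP_N}\chi(p)p^{-it}\ll N/(1+|t|)+N\log^{-A}X$ for $X^\eta\le N\le X$, $|t|\le X$.
\end{enumerate}
\end{Lemma}

See Theorems 9.1, 9.4 and 9.6 in \cite{IK} for (i) and (ii), and Theorem 10.1 in \cite{Mo} for (iii). Part (iv) is the standard consequence of the Vinogradov--Korobov zero-free region.

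\begin{Lemma}[Fundamental Lemma 6.3 in \cite{IK}]\label{fl}
Let $2\le w\le D$ and $s=\log D/\log w$. There are $\mu^\pm$, bounded by $1$ and supported on $[1,D]$, with $\mu^-*1\le\varrho(\cdot,w)\le\mu^+*1$ and $\sum_d(\mu^+(d)-\mu^-(d))/d\ll e^{-s}/\log w$.
\end{Lemma}

\subsection{Exponential sums over tubes}\mbox{}

For the rest of Section 2,
$$X=MN,\qquad X^\eps\le T\le X^{8/9-\eps},\qquad K=YT/M .$$
Let $\lambda=(\lambda_0,\dots,\lambda_{r-1})$ with $\lambda_0=1$ and $\lambda_i\asymp1$. For $m\in\mathbb R^r$ define $z=z(m)$ by
$$z_0=m_0/M,\qquad z_i=(m_i-\lambda_im_0)T/M\quad(1\le i<r).$$
The tube $|z|\ll1$ has volume $\asymp\cV:=M^r/T^{r-1}$. A \emph{relation} for $\lambda$ is a vector $k\in\mathbb Z^r$ with $|k_i|\le K$ for all $i$ and $|k\cdot\lambda|\le K/T$. We call $\lambda$ \emph{regular} if $0$ is its only relation.

\begin{Lemma}\label{tube}
\begin{enumerate}[(i)]
\item The number of $m\in\mathbb Z^r$ with $|z(m)|\ll1$ is $O(\cV)$ times the number of relations, $0$ included.
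\item Let $\lambda$ be regular. If $\Psi$ is supported in $|z|\ll1$ and $\partial^\alpha\Psi\ll_\alpha Y^{|\alpha|/2}$ for all $\alpha$, then $\sum_{m\in\mathbb Z^r}\Psi(z(m))=\cV\big(\int\Psi+O(X^{-A})\big)$.
\item Let $\lambda$ be regular. Every point with $|z|\ll1$ is within $O(Y^{-1/2})$ of some $z(m)$, $m\in\mathbb Z^r$. A hyperplane contains $O(\cV Y^{-1/2})$ integer points of the tube.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $k^*=(Mk\cdot\lambda,Mk_1/T,\dots,Mk_{r-1}/T)$. Poisson summation gives
$$\sum_m\Psi(z(m))=\cV\sum_{k\in\mathbb Z^r}\int\Psi(z)e(-k^*\cdot z)\,dz.$$
If $|k^*|$ is less than a small multiple of $Y$, then $k$ is a relation. For (i), use a nonnegative majorant whose Fourier transform has compact support. In (ii) the points $k^*$ are $\gg Y$ apart, and the integral is $\ll_j(|k^*|/Y^{1/2})^{-j}$ for every $j$. For (iii), apply (ii) to bump functions on a ball and on a slab of width $Y^{-1/2}$.
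\end{proof}

\begin{Lemma}\label{osc}
Let $f$ be a subpolynomial function from a Hardy field, with $T\le X^{c(f)-\eps}$. There is $\sigma>0$ with the following property. Let $\lambda$ be regular. Let $\Psi$ have bounded gradient and be supported where $z_0\asymp1$, $|z|\ll1$. Let $\Phi(m)$ be a sum of $O(1)$ expressions $f(am_i)-f(bm_j)$, in each of which $a,b\asymp N$ and $a\lambda_i=b\lambda_j(1+O(1/T))$. Suppose that the terms involving $m_1$ amount either to $-f(bm_1)$, or to $f(am_1)-f(bm_1)$ with $|a-b|\ge NX^{-\sigma}$. Then
$$\sum_{m\in\mathbb Z^r}\Psi(z(m))e(\Phi(m))\ll\cV X^{-\sigma}.$$
\end{Lemma}

\begin{proof}
Take $q$ large and $G$ as in Lemma \ref{hardy}, and put $G_0=|G(X)|$. Then $|G(x)|\asymp G_0$ and $|G'(x)|\asymp G_0/X$ for $x\asymp X$. Let
$$L=(G_0/T)^{1/(q-1)},\qquad B=L^{1/10},\qquad S=[L/B^2].$$
For large $q$ we have $X^{\eps/2q}\le L\le Y^{1/4}$. We take $\sigma$ so small that $X^\sigma\le B^{1/2}$.

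By Lemma \ref{tube}(iii) there is $v\in\mathbb Z^r$ with $z(v)=(1/L,B/L,0,\dots,0)+O(L^{-2})$. Let $m$ be a real point with $z_0\asymp1$, $|z|\ll1$, and put $\tau=v_0/m_0\asymp1/L$. Then
$$v_i/m_i=\tau(1+O(1/T))\quad(i\ne1),\qquad v_1/m_1=\tau(1+B'/T),\quad B'\asymp B.$$
The $q$-th derivative of $f(am_i)$ in the direction $v$ is $(v_i/m_i)^qG(am_i)$. Also $G(am_i)-G(bm_j)\ll G_0/T$ for each expression in $\Phi$. Hence
$$\partial_v^q\Phi(m)=\tau^q\Big(\big((1+B'/T)^q-1\big)\Delta+O(G_0/T)\Big),$$
where $\Delta$ is $-G(bm_1)$ or $G(am_1)-G(bm_1)$. In both cases $G_0B^{-1/2}\ll|\Delta|\ll G_0$. Therefore $B^{1/2}/L\ll|\partial_v^q\Phi(m)|\ll B/L$.

For $0\le s\le S$ we have $z(m+sv)=z(m)+O(1/B)$. Shifting $m$ by $sv$ and averaging over $s$, we find that our sum equals
$$\sum_m\Psi(z(m))\,\frac1S\sum_{s=1}^Se(\Phi(m+sv))+O(\cV/B).$$
Lemma \ref{vdc}, with $\beta\asymp L^{-0.95}$, $h\asymp L^{0.05}$ and $S\asymp L^{0.8}$, shows that the inner average is $O(L^{-1/(3R)})$. Lemma \ref{tube}(i) finishes the proof.
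\end{proof}

\subsection{Counting closed walks}\mbox{}

Let $X^\eta\le N\le X^{1/3}$, and write $Q=X^{1/9}$, $N=Q^\nu$. Let $\cR$ be the set of fractions $a/b$ with distinct $a,b\in\cP_N$. For $\rho=(\rho_1,\dots,\rho_r)\in\cR^r$ write $\rho_i=a_i/b_i$ and $\lambda_i=\rho_1\cdots\rho_i$.

We call $\rho$ an \emph{$r$-cycle} if $\lambda_r=1+O(1/T)$. Its relations are those of $(1,\lambda_1,\dots,\lambda_{r-1})$. A \emph{walk} on $\rho$ is a point $m\in\mathbb Z^r$ with $m_i\asymp M$ and
$$0<|a_im_{i-1}-b_im_i|\ll X/T\qquad(1\le i\le r,\ m_r=m_0).$$
Every walk lies in the tube $|z|\ll1$. We choose
\begin{equation}\label{r}
r=4\ \ (\tfrac73<\nu\le3),\qquad r=6\ \ (2<\nu\le\tfrac73),\qquad r=8\ \ (1\le\nu\le2),
\end{equation}
and for $\nu<1$ we fix an even $r\ge1/\eta$. In every case $N^r\ge TX^\eps$.

\begin{Proposition}\label{count}
With this choice of $r$ the following hold.
\begin{enumerate}[(i)]
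\item There are $O(N^{2r}/T)$ $r$-cycles. For fixed $\sigma'>0$, only $O(X^{-\sigma}N^{2r}/T)$ of them have $|a_2-b_1|<NX^{-\sigma'}$.
\item There are $O(X^{-\sigma}N^{2r}/T)$ irregular $r$-cycles, and together they carry $O(X^{-\sigma}\cV N^{2r}/T)$ walks.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use three facts throughout.
\begin{enumerate}
\item[(F1)] A nonzero integer of size $X^{O(1)}$ has $O(1)$ divisors in $\cP_N$.
\item[(F2)] An interval of length $O(1/T)$ contains $O(1+N^{2i}/T)$ reduced fractions with denominator $O(N^i)$.
\item[(F3)] For a finite family $\cF$ of points in $\mathbb R$ or $\mathbb R^2$, let its \emph{energy} $E(\cF)$ be the number of pairs at sup-distance $\le1$. Then $\cF\times\cF'$ contains $O((E(\cF)E(\cF'))^{1/2})$ pairs at distance $O(1)$.
\end{enumerate}
The last one follows by cutting into unit boxes and applying the Cauchy--Schwarz inequality.

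\smallskip
\emph{Proof of} (i). Choosing $\prod a_i$ first and then $\prod b_i$, we see that for every $j$ the number of $j$-cycles is $O(N^j+N^{2j}/T)$. This gives the first claim.

For the second, there are $O(N+N^2X^{-\sigma'})$ pairs $(a_2,b_1)$. Given such a pair, the quotient formed by the other primes lies in an interval of length $O(1/T)$. If its reduced numerator has $i\ge1$ prime factors, (F2) leaves $O(N^{r-1-i}(1+N^{2i}/T))$ choices for these primes. The sum over $i$ is $O(N^{r-2}+N^{2r-2}/T)$. If the quotient is $1$, then $a_2/b_1=1+O(1/T)$, and this accounts for $O(N^r+N^{r+1}/T)$ cycles. The claim follows since $N^r\ge TX^\eps$.

\smallskip
\emph{Proof of} (ii). If $K<1$ all cycles are regular, so let $K\ge1$. Then $\nu\ge1$, and
\begin{equation}\label{sizes}
K\le Q^{\nu-1}X^{-\eps/2},\qquad T\le Q^8X^{-\eps},\qquad N^2K/T=YN^2/M\le Y .
\end{equation}
From now on we allow arbitrary constants in the bounds $k_i\ll K$, $k\cdot\lambda\ll K/T$ defining a relation. Rotating a cycle together with its relation then gives another such pair. A nonzero relation cannot be supported on one position or on two adjacent positions. Indeed, $|k_0+k_1\rho_1|\ge1/(2N)$ unless $k_0=k_1=0$, because $K=o(N)$.

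For $1\le l\le j$, let $\cF_{j,l}$ be the family of points
$$(T\log\lambda_j,\ Tx/K),\qquad x=k_0+k_1\lambda_1+\dots+k_l\lambda_l,$$
indexed by $\rho\in\cR^j$ and integers $k_i\ll K$ with $k_l\ne0$. Let $E_{j,l}$ be its energy. Let $Z_l=N^{4l}\zeta_l$ be the number of pairs in $\cF_{l,l}$ with $|x-x'|\le K/T$.

\smallskip
\emph{Step 1.} We claim that
\begin{equation}\label{Z}
\zeta_1\lessapprox K^3(N^{-2}+M^{-1}),\qquad\zeta_2\lessapprox K^5(N^{-4}+M^{-1}),\qquad\zeta_3\ll K^2\zeta_2 .
\end{equation}
For $l\le2$ write $x=u/b$, where $b=b_1\cdots b_l$ and $u\ll KN^l$. Then $u-k_0b$ equals $a_1k_1$ or $a_1(k_1b_2+k_2a_2)$, and is nonzero. Choosing $k_0,\dots,k_{l-1}$ and using (F1), we see that each pair $(u,b)$ arises $O(K^l)$ times. Given $b$ and $b'$, the condition $ub'-u'b\ll N^{2l}K/T$ has $O(K\gcd(b,b')+N^{2l}K^2/T)$ solutions $(u,u')$. Summing over $b,b'$ gives the first two bounds. For $l=3$ we have $x=k_0+\rho_1\tilde x$ with $\tilde x$ as in $\cF_{2,2}$. Apply (F3) to each pair of the $O(KN^2)$ choices of $(k_0,\rho_1)$.

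\smallskip
\emph{Step 2.} Put
$$e_1=0,\qquad e_j=\frac{T}{N^{4j}}\max_{1\le l<j}E_{j,l},\qquad e_j^0=1+\frac T{N^{2j}}.$$
Let $\mathcal N_j$ count the pairs consisting of a $2j$-cycle and a nonzero relation for it. We claim that
\begin{equation}\label{N}
\mathcal N_j\ll\big(e_j+(e_je^0_j)^{1/2}\big)N^{4j}/T .
\end{equation}
We have seen that $\mathcal N_1=0$, so let $j\ge2$. Call a position $i$ bad if $k_i\ne0$ and $k_{i+1}=\dots=k_{i+j-1}=0$, with indices mod $2j$. Two bad positions must be opposite. So after a rotation neither $0$ nor $j$ is bad.

Cut the cycle and the relation into halves at these two positions. Each half either lies in some $\cF_{j,l}$ with $1\le l<j$, or has all $k_i=0$. The halves of the second kind have energy $O(e_j^0N^{4j}/T)$, by the count of $2j$-cycles, and at most one half is of this kind. The data $(\lambda_j,x)$ and $(\lambda_j',x')$ of the two halves satisfy
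\begin{equation}\label{match}
\lambda_j=1/\lambda'_j+O(1/T),\qquad x=-x'/\lambda_j'+O(K/T).
\end{equation}
Since $x'\ll K$, the map $(\lambda_j',x')\mapsto(1/\lambda_j',-x'/\lambda_j')$ is bi-Lipschitz in our coordinates. Now (F3) gives \eqref{N}.

\smallskip
\emph{Step 3.} We claim that
\begin{equation}\label{rec}
e_j\ll\max_{1\le l<j}\Big\{\zeta_l\Big(1+\frac T{N^{2(j-l)+2}}\Big)+\frac{K^2}{N^{2(j-l)}}(e_l+e_l^0)\Big\}.
\end{equation}
Fix $l$ and put $\tilde E_s=N^{-2s}E_{l+s,l}$. In a pair counted by $E_{l+s,l}$, consider the fraction $\rho_{l+1}\cdots\rho_{l+s}/(\rho'_{l+1}\cdots\rho'_{l+s})$. Let $i\le2s$ be the number of prime factors of its reduced numerator.

By (F2), the pairs with $i=2s$ number $O((1+N^{4s}/T)Z_l)$. A fraction with $i<2s$ arises $O(N^{2s-i})$ times. It is a product of $\lceil i/2\rceil$ elements of $\cR$ divided by a product of $\lfloor i/2\rfloor$ elements of $\cR$. So (F3) gives
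$$\tilde E_s\ll(N^{-2s}+N^{2s}/T)Z_l+\sum_{i<2s}\big(\tilde E_{\lceil i/2\rceil}\tilde E_{\lfloor i/2\rfloor}\big)^{1/2}.$$
The factor $\tilde E_s^{1/2}$ in the last term can be absorbed on the left. By induction on $s$,
$$\tilde E_s\ll(N^{-2}+N^{2s}/T)Z_l+E_{l,l}.$$
A pair counted by $E_{l,l}$ yields the $2l$-cycle $(\rho_1,\dots,\rho_l,1/\rho_l',\dots,1/\rho_1')$, together with the possibly zero relation
$$(k_0-k_0',k_1,\dots,k_{l-1},k_l-k_l',-k'_{l-1},\dots,-k_1').$$
This map is $O(K^2)$-to-one, so \eqref{N} gives $E_{l,l}\ll K^2(e_l+e_l^0)N^{4l}/T$. Taking $s=j-l$ proves \eqref{rec}.

\smallskip
\emph{Step 4: $r=6$ and $r=8$.} Let $1\le\nu\le7/3$. Insert \eqref{Z} into \eqref{rec} and replace $K,T,M$ by $Q^{\nu-1},Q^8,Q^{9-\nu}$. Every term contains a factor $K$, so by \eqref{sizes} a saving $X^{-\eps/2}$ remains in hand. The first term in \eqref{rec} then has the following exponent in base $Q$:
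$$\begin{array}{ll}
(j,l)=(2,1):&\max(\nu-3,\ 5-3\nu)\le6-2\nu,\\
(j,l)=(3,1):&\max(\nu-3,\ 5-5\nu)\le0,\\
(j,l)=(3,2):&\max(\nu-5,\ 6\nu-14,\ 3-3\nu,\ 2\nu-6)\le0,\\
(j,l)=(4,3):&\max(1-\nu,\ 4\nu-8)\le0\quad\text{if }\nu\le2.
\end{array}$$
For $(4,1)$ and $(4,2)$ it is no larger than for $(3,1)$ and $(3,2)$. In the second term, $K^2N^{-2(j-l)}$ has exponent at most $-2(j-l)$.

It follows in turn that $e_j+e_j^0$ has exponent at most $8-2\nu$, $6-2\nu$ and $\max(0,4-2\nu)$ for $j=1,2,3$. Hence $e_3\lessapprox X^{-\eps/2}$ for $2\le\nu\le7/3$, and $e_4\lessapprox X^{-\eps/2}$ for $1\le\nu\le2$. In these ranges $e^0_3$, respectively $e^0_4$, is bounded. Now \eqref{N} and Lemma \ref{tube}(i) give (ii).

\smallskip
\emph{Step 5: $r=4$ and $\lambda_4=1$.} Let $7/3<\nu\le3$. There are $O(N^4)$ cycles with $\lambda_4=1$, which is acceptable. We count their walks directly.

Put $H_1=X/T\le YN$. From a given $m$, consider the steps $(a/b,m')$ with $0<|am-bm'|\ll H_1$. If $a$ is prescribed, there are $O(H_1)$ steps by (F1). The same bound holds if $b$ is prescribed. For if $b\nmid m$, the value of $am-bm'$ fixes $a$ modulo $b$, and if $b\mid m$, that value has only $O(H_1/N)$ possibilities. So there are $O(H_1N)$ steps in all, and $O(1+M/T)=O(Y)$ steps if $a/b$ is prescribed.

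If the product of two cyclically consecutive $\rho_i$ involves no cancellation, they determine the other two up to $O(1)$ choices. This gives $\lessapprox M(H_1N)^2$ walks. Otherwise the second and third steps each share a prime with the preceding step, and the fourth is determined. This gives $O(MH_1^3N)\lessapprox M(H_1N)^2$ walks. Since $\cV N^8/T=(H_1N)^4$, it remains to note that
$$M/(H_1N)^2=T^2/(MN^4)\le Q^{7-3\nu}X^{-2\eps}\le X^{-2\eps}.$$

\smallskip
\emph{Step 6: $r=4$ and $\lambda_4\ne1$.} After a rotation, a nonzero relation has $k_1k_3\ne0$. By \eqref{match}, both halves then lie in the subfamily $\cG\subset\cF_{2,1}$ defined by the condition that $x+\lambda_2v/b\ll K/T$ for some $b\in\cP_N$ and some nonzero integer $v\ll KN$. With $u=k_0b_1+k_1a_1\ne0$ this condition reads
$$ub_2b+a_1a_2v\ll N^3K/T.$$
By (F1) it has $O(KN^3(1+N^3K/T))$ solutions $(u,b_2,b,a_1,a_2,v)$. Given $u$, $a_1$ and $k_1$, there are $O(1)$ pairs $(k_0,b_1)$ with $k_0\ne0$. There are $O(N^4K)$ members with $k_0=0$. Hence
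$$|\cG|\ll N^4K+N^6K^3/T.$$
Note also that $x=u/b_1$ is a reduced fraction, and that $x$ and $\rho_1$ determine $k_0,k_1$. By \eqref{sizes}, an interval of length $O(K/T)$ contains $\lessapprox1$ values of $x$.

Suppose first that $N^3\le c_0T$, with $c_0$ a small constant. Then no $a_i$ equals any $b_{i'}$, for otherwise $\lambda_4$ would be a quotient of two distinct integers of size $O(N^3)$. Given the first half, \eqref{match} leaves $\lessapprox1$ choices for $x'$, and hence for $b_3$. The reduced fraction $a_3a_4/b_4$ then lies in an interval of length $O(N/T)$, so it has $O(1)$ values. Thus there are $\lessapprox|\cG|$ pairs of a cycle and a relation.

If $N^3>c_0T$, we bound the number of such pairs by $O(E(\cG))$, using (F3). By (F2), the number of $\rho_2\ne\rho_2'$ with $\rho_2/\rho_2'$ in a given interval of length $O(1/T)$ is
$$\ll1+N^4/T+N(1+N^2/T)\ll N^4/T.$$
So pairs with $\rho_2\ne\rho_2'$ contribute $O(Z_1N^4/T)$ to $E(\cG)$. If $\rho_2=\rho_2'$, the first member leaves $\lessapprox1$ choices for $\rho_1'$ and $x'$. These pairs contribute $\lessapprox|\cG|$.

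In both cases, \eqref{Z} shows that the total is
$$\lessapprox\frac{N^8}T\Big(\frac{TK}{N^4}+\frac{K^3}{N^2}\Big)\le\frac{N^8}T\,(Q^{7-3\nu}+Q^{\nu-3})X^{-\eps}\ll\frac{N^8}TX^{-\eps}.$$
Together with Lemma \ref{tube}(i), this completes the proof.
\end{proof}

\section{Uniform distribution}

In this section we prove Theorem \ref{main}. Most of the work lies in the implication $(3)\Rightarrow(2)$. Writing $f=P+g$ as in Lemma \ref{hardy}, we shall distinguish three cases:
\begin{enumerate}[(a)]
\item $c(f)>1-\theta$ (Theorems \ref{tw} and \ref{primes}(i));
\item $c(f)\le1-\theta$ and $P-P(0)\in\mathbb Q[x]$ (Theorems \ref{untw} and \ref{primes}(ii));
\item $c(f)\le1-\theta$ and $P-P(0)\notin\mathbb Q[x]$ (Theorem \ref{third}).
\end{enumerate}

Fix a smooth function $0\le V\le1$, supported in $[1/4,9]$ and equal to $1$ on $[1/2,8]$. Let $X=MN$. A sequence $\omega$ is of
\begin{itemize}
\item \emph{type I} if $\omega(n)=\sum_{dm=n}\gamma(d)V(m/M)$, where $\gamma$ is bounded and supported on $(N,2N]$, and $1/2\le N\le X^{0.51}$;
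\item \emph{type II} if $\omega=1_{\cP_N}*\alpha$, where $\alpha$ is bounded and supported on $[M/2,8M]$, and $X^\eta\le N\le X^{1/3}$.
\end{itemize}
Let $W\in C_c^\infty(\mathbb R)$ be real and even, with $\widehat W(t)=\int W(x)e^{-itx}dx\ge0$. Put
$$\cJ(\omega)=\int\widehat W\Big(\frac tT\Big)\Big|\sum_n\omega(n)n^{-it}\Big|^2dt=2\pi T\sum_{n,n'}\omega(n)\overline{\omega(n')}\,W\Big(T\log\frac n{n'}\Big).$$

\begin{Theorem}\label{tw}
Let $f$ be a subpolynomial function from a Hardy field, and let $X^\eps\le T\le X^{\min(c(f),8/9)-\eps}$. If $\omega$ is of type I or II, then $\cJ(\omega\,e(f))\ll X^{2-\sigma}$.
\end{Theorem}

\begin{proof}
\emph{Type I.} We have
$$\cJ\ll T\sum_{N<a,b\le2N}\Big|\sum_{m_0,m_1}V\Big(\frac{m_0}M\Big)V\Big(\frac{m_1}M\Big)W\Big(T\log\frac{am_0}{bm_1}\Big)e(f(am_0)-f(bm_1))\Big|.$$
The inner sum runs over the tube with $\lambda=(1,a/b)$ and $\cV=M^2/T$. If $\lambda$ is regular, it is $O(\cV X^{-\sigma})$ by Lemma \ref{osc}. A nonzero relation has $k_0k_1\ne0$ and $k_0b+k_1a\ll YN/M$. By the divisor bound, the number of such $(a,b,k_0,k_1)$ is $\lessapprox KN(1+N/M)\lessapprox N^2X^{-1/9+1/50}$. By Lemma \ref{tube}(i), $\cJ\ll TN^2\cV X^{-\sigma}=X^{2-\sigma}$.

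\emph{Type II.} For later use we allow a factor $\chi(n)$ in $\omega$, where $\chi$ is a Dirichlet character. Write $n=am$ and $n'=bm'$ with $a,b\in\cP_N$. The terms of $\cJ$ with $a=b$ or $n=n'$ contribute $O(TX+X^2/N)$. The others form a quadratic form in $\alpha\chi$, whose matrix is $2\pi T$ times
$$\mathbf A(m,m')=V\Big(\frac mM\Big)V\Big(\frac{m'}M\Big)\sum_{\substack{a/b\in\cR\\ am\ne bm'}}\chi(a)\overline{\chi(b)}\,W\Big(T\log\frac{am}{bm'}\Big)e(f(am)-f(bm')).$$
This matrix is Hermitian. Hence, with the even number $r$ of Proposition \ref{count},
\begin{equation}\label{trace}
\cJ\ll X^{2-\sigma}+TM(\operatorname{tr}\mathbf A^r)^{1/r},\qquad\text{and}\qquad TM(\cV N^{2r}/T)^{1/r}=X^2 .
\end{equation}
The trace is a sum over $r$-cycles $\rho$ and walks $m$ on them. Its terms are
$$\Psi_\rho(z(m))\,e(\Phi_\rho(m))\prod_i\chi(a_i)\overline{\chi(b_i)},$$
where
$$\Psi_\rho=\prod_{i=1}^rV\Big(\frac{m_i}M\Big)^2W\Big(T\log\frac{a_im_{i-1}}{b_im_i}\Big),\qquad\Phi_\rho=\sum_{i=1}^r\big(f(a_im_{i-1})-f(b_im_i)\big).$$
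As a function of $z$, $\Psi_\rho$ has bounded derivatives of every order and is supported where $z_0\asymp1$, $|z|\ll1$.

By Proposition \ref{count}(ii) we may discard the irregular cycles. For the regular ones, Lemma \ref{tube}(iii) allows us to drop the conditions $a_im_{i-1}\ne b_im_i$. Thus
\begin{equation}\label{reg}
\operatorname{tr}\mathbf A^r=\sum_{\rho\text{ regular}}\ \prod_i\chi(a_i)\overline{\chi(b_i)}\sum_{m\in\mathbb Z^r}\Psi_\rho(z(m))e(\Phi_\rho(m))+O(X^{-\sigma}\cV N^{2r}/T).
\end{equation}
So far we have used only that $f$ is real and $X^\eps\le T\le X^{8/9-\eps}$.

The terms of $\Phi_\rho$ involving $m_1$ are $f(a_2m_1)-f(b_1m_1)$. By Proposition \ref{count}(i), Lemma \ref{osc} applies to all but $O(X^{-\sigma}N^{2r}/T)$ regular cycles. For the remaining ones the inner sum is $O(\cV)$. So $\operatorname{tr}\mathbf A^r\ll X^{-\sigma}\cV N^{2r}/T$, and \eqref{trace} gives the result.
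\end{proof}

\begin{Theorem}\label{untw}
Let $\chi$ be a fixed Dirichlet character and suppose that $\widehat W(0)=0$. Let $T_0:=\exp(\log^{1/10}X)\le T\le X^{8/9-\eps}$. If $\omega$ is of type I or II, then $\cJ(\omega\chi)\ll X^2\log^{-A}X$.
\end{Theorem}

\begin{proof}
Note that $\widehat W(u)\ll u^2(1+|u|)^{-A}$.

\emph{Type I.} Mellin inversion gives
$$\sum_m\chi(m)V\Big(\frac mM\Big)m^{-it}\ll\frac M{(1+|t|)^A}+M^{1/2}\int\frac{|L(\frac12+it+iu,\chi)|}{(1+|u|)^A}\,du.$$
The first term contributes $O(X^2/T^2)$ to $\cJ$. By the Cauchy--Schwarz inequality and Lemma \ref{dir}(i),(iii), the second contributes $O(X(T+T^{1/2}N)\log^4X)$. This is $O(X^{2-\sigma})$.

\emph{Type II.} Put $\Pi(t)=\sum_{p\in\cP_N}\chi(p)p^{-it}$ and $\cM(t)=\sum_m\alpha(m)\chi(m)m^{-it}$. By Lemma \ref{dir}(iv), for all real $t$,
\begin{equation}\label{pt}
\widehat W(t/T)|\Pi(t)|^2\ll N^2(1+|t|/T)^{-2}\log^{-A}X.
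\end{equation}
If $T\le M$, the result follows from \eqref{pt} and Lemma \ref{dir}(i). So let $T>M$, which forces $N\ge X^{1/9}$.

Suppose that $N\le X^{1/7}$. The range $|t|>X$ is negligible. The $t$ with $|\Pi(t)|\le NX^{-1/60}$ contribute $\ll TMN^2X^{-1/30}\le X^{2+2/63-1/30}$. By Lemma \ref{dir}(i) applied to $\Pi^9$, a $1$-separated set of the other $t\in[-X,X]$ has $O(X^{3/10}\log X)$ elements. By Lemma \ref{dir}(ii), the integral of $|\cM|^2$ over all these $t$ is $O(M^2\log X)$. Now apply \eqref{pt}.

Finally let $N>X^{1/7}$. We use \eqref{trace} and \eqref{reg} with $f=0$. By Lemma \ref{tube}(ii), the sums over $m$ may be replaced by integrals. By Proposition \ref{count}(ii), the integrals belonging to irregular cycles may then be added back. Put $\Theta(t)=|\Pi(t)|^2-\sum_{p\in\cP_N}|\chi(p)|^2$. By Fourier inversion, the main term becomes
$$(2\pi T)^{-r}\int_{\mathbb R^r}\prod_{i=1}^r\Big(\widehat W(t_i/T)\Theta(t_i)\int V(y/M)^2y^{\sqrt{-1}\,(t_i-t_{i+1})}dy\Big)\,dt_1\cdots dt_r,$$
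where $t_{r+1}=t_1$. The inner integrals are $O(M(1+|t_i-t_{i+1}|)^{-2})$. By the inequality of the means, the main term is
$$\ll(M/T)^r\Big(TN^r+\int\widehat W(t/T)^r|\Pi(t)|^{2r}dt\Big).$$
Since $N^r\ge TX^\eps$, it suffices to show that the last integral is $O(N^{2r}\log^{-A}X)$.

If $r=6$ or $r=8$, then $N^{r-1}\ge T$. The bound then follows from \eqref{pt} and Lemma \ref{dir}(i) applied to $\Pi^{r-1}$.

If $r=4$, the integral is $\ll\int\widehat W(t/T)|\Pi\cdot\Pi^3|^2dt$. This is $\cJ$ for a type II sequence with $X$ replaced by $N^4\ge X$. For that sequence $\nu=9/4$, so by \eqref{r} it falls under the case $r=6$, which is already proved.
\end{proof}

We now pass to the primes. Put
$$S_U(\omega;y)=\frac Uy\sum_{y<n\le ye^{1/U}}\omega(n).$$

\begin{Theorem}\label{primes}
Let $U=X^u$ with $0<u<8/9$.
\begin{enumerate}[(i)]
\item If $f$ is a subpolynomial function from a Hardy field and $u<c(f)$, then
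$$\int_X^{4X}|S_U(1_\cP e(f);y)|\,dy=o\Big(\frac X{\log X}\Big),\qquad\int_X^{4X}|S_U(e(f);y)|\,dy=o(X).$$
\item Let $\chi$ be a fixed character, and let $\delta_\chi$ be $1$ if $\chi$ is principal and $0$ otherwise. Then
$$\int_X^{4X}\Big|S_U(1_\cP\chi;y)-\frac{\delta_\chi}{\log X}\Big|\,dy=o\Big(\frac X{\log X}\Big).$$
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $U_0=T_0^2$. In cases (i) and (ii) respectively, define
$$\|\omega\|=\int_X^{4X}|S_U(\omega e(f);y)|\,dy,\qquad\|\omega\|=\int_X^{4X}|S_U(\omega\chi;y)-S_{U_0}(\omega\chi;y)|\,dy.$$
Both seminorms are $\ll\sum_{X<n\le5X}|\omega(n)|$. The prime number theorem in progressions, with the classical error term, gives $S_{U_0}(1_\cP\chi;y)=(\delta_\chi+o(1))/\log X$. So in both cases we must show that $\|1_\cP\|=o(X/\log X)$.

\smallskip
\emph{Sequences of type I and II.} Let $\psi(s)=(e^{is}-1)/(is)$. By the Cauchy--Schwarz inequality and Plancherel's theorem in the variable $\log y$,
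$$\|\omega\|^2\ll\int|\mathfrak m(t)|^2\Big|\sum_n\tilde\omega(n)n^{-it}\Big|^2dt.$$
In case (i), $\tilde\omega=\omega e(f)$ and $\mathfrak m=\psi(t/U)$. In case (ii), $\tilde\omega=\omega\chi$ and $\mathfrak m=\psi(t/U)-\psi(t/U_0)$.

Choose $\eps$ with $u+2\eps<8/9$, and in case (i) also $u+2\eps<c(f)$. Since $\mathfrak m\ll U/|t|$, Lemma \ref{dir}(i) shows that the range $|t|>UX^\eps$ contributes $O(X^{2-\sigma})$. Fix $W$ with $\widehat W\ge1$ on $[-1,1]$. In case (i), apply Theorem \ref{tw} with $T=UX^\eps$. In case (ii), $\mathfrak m\ll1/T_0$ for $|t|\le T_0$, so Lemma \ref{dir}(i) handles that range. On the remaining dyadic ranges apply Theorem \ref{untw} to $-W''$, whose transform is $t^2\widehat W(t)$. In both cases we obtain
\begin{equation}\label{types}
\|\omega\|\ll X\log^{-A}X\qquad\text{for $\omega$ of type I or II.}
\end{equation}
Taking $N=1/2$ gives the second assertion of (i).

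\smallskip
\emph{Decomposition of the primes.} Let $w=(5X)^{1/3}$. Let $\gamma(1)=1$, let $\gamma(p)=-1$ for primes $w<p\le X^{1/2}$, and let $\gamma=0$ elsewhere. Then $\sum|\gamma(d)|/d\ll1$. On $(X,5X]$ we have
$$1_\cP=\gamma*\varrho(\cdot,w),$$
except at the $O(X/\log^2X)$ products of two primes exceeding $X^{1/2}$.

Choose $w_0=2^{-I}w\in(X^\eta,2X^\eta]$ with $I\in\mathbb N$, and let $N$ run over $w_0,2w_0,\dots,w/2$. Then $N\le X^{1/3}$, and
$$\varrho(\cdot,w)=\varrho(\cdot,w_0)-\sum_N1_{\cP_N}*\varrho(\cdot,2N)-\sum_N\varrho_N.$$
Here $\varrho_N$ is the indicator function of the numbers $pp'm$ with $p,p'\in\cP_N$ and $\varrho(m,N)=1$. For $X^{1/2}\le y\le5X$, the standard sieve upper bound gives
$$\sum_N\sum_{n\le y}\varrho_N(n)\ll\sum_{N\le\sqrt y}\Big(\frac{N^2}{\log^2N}+\frac y{\log^3N}\Big)\ll_\eta\frac y{\log^2X}.$$
Apply Lemma \ref{fl} to $\varrho(\cdot,w_0)$ with $D=X^{1/100}$. Replacing $\varrho(\cdot,w_0)$ by $\mu^+*1$ makes an error whose $\ell^1$-norm on $[1,y]$ is $O(\eta^{-1}e^{-1/(200\eta)}y/\log X)$, with an absolute constant.

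Now convolve with $\gamma$. The function $\gamma*\mu^+$ is bounded and supported on $[1,X^{0.51}]$. So on $(X,5X]$ the function $\gamma*\mu^+*1$ is a sum of $O(\log X)$ sequences of type I. On the same interval each $1_{\cP_N}*\gamma*\varrho(\cdot,2N)$ agrees with a sequence of type II. By \eqref{types},
$$\limsup_{X\to\infty}\frac{\log X}X\,\|1_\cP\|\ll\eta^{-1}e^{-1/(200\eta)}.$$
Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (3) fails. Then $|f'-P'|\ll1/H$ for some $P\in\mathbb Q[x]$. Let $h\ge1$ be an integer with $hP\in\mathbb Z[x]$. If $\kappa$ is small, $h(f-P)$ varies by at most $1/10$ on $I_x$. So every average of $e(hf(n))$ over integers in $I_x$ has modulus at least $1/2$, and both (1) and (2) fail.

Suppose that (3) holds. The hypotheses are unchanged when $f$ is replaced by $hf$, so we take $h=1$. Let $x\in[X,2X]$. Put $\ell=1$ if $\cA=\mathbb N$ and $\ell=1/\log X$ if $\cA=\cP$. Choose $u$ with $1-\theta<u<8/9$, and in case (a) also $u<c(f)$. For bounded $\omega$ and any interval $I\subset[X,4X]$,
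\begin{equation}\label{avg}
\sum_{n\in I}\omega(n)=\int_IS_U(\omega;y)\,dy+O(X/U).
\end{equation}
Here $X/U=o(\ell H(x))$. Also $H(x)\asymp H(X)$. So if $\int_X^{4X}|\Delta|=o(\ell X)$, then $\int_{I_x}|\Delta|=o(\ell H(x))$ for all $x\in[X,2X]$ outside a set of measure $o(X)$. In particular, by Theorem \ref{primes}(ii), $|\cA\cap I_x|\sim\kappa\ell H(x)$ outside such a set. It remains to show that $\sum_{n\in\cA\cap I_x}e(f(n))=o(\ell H(x))$ outside such a set.

\emph{Case} (a). This follows from \eqref{avg} and Theorem \ref{primes}(i).

\emph{Case} (b). Move $P(0)$ into $g$. Since $|g'|\le x^{-\theta+o(1)}$, the function $g$ varies by $O(X^{-\sigma})$ on intervals of length $O(X/U)$. The sequence $e(P(n))$ is periodic. On the reduced residue classes it is a combination of characters. So Theorem \ref{primes}(ii), or periodicity alone when $\cA=\mathbb N$, gives
$$S_U(1_\cA e(f);y)=C\ell\,e(g(y))+\Delta(y),\qquad\int_X^{4X}|\Delta|=o(\ell X),$$
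with a constant $C$. By the first derivative test and (3), $\int_{I_x}e(g(y))\,dy\ll1/|g'(x)|=o(H(x))$.

\emph{Case} (c). Now $f$ is $\theta$-exceptional, so we may fix $1/3<\theta'<\theta$. On intervals of length $X^{\theta'}$ the function $g$ varies by $O(X^{-\sigma})$. By Weyl's theorem, the mean of $e(P(n))$ times any fixed periodic function over such an interval tends to $0$, uniformly in the position of the interval. This settles $\cA=\mathbb N$. Applying it to $\Lambda_w$ and using Theorem \ref{third}, we get
$$\int_X^{4X}\Big|\sum_{y<p\le y+X^{\theta'}}e(f(p))\Big|\,dy=o(\ell X^{1+\theta'}).$$
Averaging over $y\in I_x$ as in \eqref{avg} completes the proof.
\end{proof}

The exponent $1/9$ is the limit of this argument. Products of three primes of size $X^{1/3}$ lead to $M=X^{2/3}$. The tube of a $4$-cycle then has volume $M^4/T^3$, and this is large only if $T<X^{8/9}$.

\section{Applications}

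\subsection{Slowly varying perturbations}\mbox{}

\begin{proof}[Proof of Theorem \ref{pert}]
Choose $u>0$ with $1-\theta<u<8/9$, so that $u<c(f)$. As $p_n$ runs over an interval of length $O(X/U)$ in $[X,5X]$, the number $b_n$ varies by $O(X^{-\sigma})$. Let $h$ be a nonzero integer. By Theorem \ref{primes}(i) and \eqref{avg},
$$\sum_{X<p_n\le X'}e(h(f(p_n)+b_n))=o(X/\log X),$$
uniformly for $X'\le2X$. Sum over dyadic ranges and apply Weyl's criterion.
\end{proof}

For example, $(p_n^a,n^b)_{n\in\mathbb N}$ is u.d.\ in $\mathbb T^2$ whenever $a\ge8/9$ is not an integer and $0<b<8/9$.

\subsection{Ergodic averages and recurrence}\mbox{}

Let $1/9<\theta\le1$ and $I_x=(x,x+x^\theta]$. Let $\xi$ be a subpolynomial function from a Hardy field with $c(\xi)>1-\theta$. The next two statements are short-interval counterparts of results in Section 4 of \cite{BKS}.

\begin{Theorem}\label{erg}
Let $\mathsf U$ be a unitary operator on a Hilbert space. Let $v^*$ be the projection of a vector $v$ onto the $\mathsf U$-invariant vectors. Then, as $x\to\infty$ outside a set of density zero,
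$$\frac1{|\cP\cap I_x|}\sum_{p\in I_x}\mathsf U^{[\xi(p)]}v\to v^*\quad\text{in norm.}$$
\end{Theorem}

\begin{proof}
Let $\alpha\in(0,1)$, and write $e(\alpha[\xi])=e(\alpha\xi)e(-\alpha\{\xi\})$. The function $e(-\alpha\{y\})$ can be approximated by a trigonometric polynomial, with the error majorized by a trigonometric polynomial of arbitrarily small mean. Case (a) above applies to $\beta\xi$ for every real $\beta\ne0$. Taking $\beta\in\alpha+\mathbb Z$ and $\beta\in\mathbb Z\setminus\{0\}$, we see that the average $\Delta_x(\alpha)$ of $e(\alpha[\xi(p)])$ over $p\in I_x$ satisfies
$$\frac1X\int_X^{2X}|\Delta_x(\alpha)|^2dx\to0.$$
Here empty averages are taken to be $0$. Integrate against the spectral measure of $v-v^*$, which has no atom at $0$, and use dominated convergence.
\end{proof}

\begin{Corollary}
Let $E\subset\mathbb Z$ have upper Banach density $d^*(E)>0$. Then, as $x\to\infty$ outside a set of density zero,
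$$|\{p\in I_x:[\xi(p)]\in E-E\}|\ge(d^*(E)-o(1))\,|\cP\cap I_x|.$$
\end{Corollary}

\begin{proof}
Furstenberg's correspondence principle (Proposition 1.1 in \cite{BKS}) gives an invertible measure preserving transformation $\mathsf T$ of a probability space and a set $B$ with $\mu(B)=d^*(E)$, such that $\mu(B\cap\mathsf T^{-n}B)>0$ implies $n\in E-E$. By Theorem \ref{erg}, the average of $\mu(B\cap\mathsf T^{-[\xi(p)]}B)$ over $p\in I_x$ is at least $\mu(B)^2-o(1)$. Each term is at most $\mu(B)$.
\end{proof}

\end{document}
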